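# Goncharov's depth conjecture in weight 8 and depth 4, and in every top even depth modulo Nielsen terms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a linear combination of multiple polylogarithms of weight 8 has depth at most 3 if and only if its third iterated truncated cobracket vanishes. The corresponding statement in weight $2k$ and depth $k$ was known for $k\le 3$. For every $k$, we prove it modulo the functions $\mathrm{Li}_{k;1,\dots,1}$ with an argument equal to 1. In particular, the higher Nielsen formula implies the higher Zagier and Gangl formulas in every even weight. The proofs use no computer calculation.

## 1. Introduction

Let $F$ be a field of characteristic 0. Let $\mathcal L(F)=\bigoplus_n\mathcal L_n(F)$ be the Lie coalgebra of multiple polylogarithms modulo products [MR, Ch, CMRR], and let $\mathcal D_d$ be the span of those of depth at most $d$. Put $B_2=\mathcal L_2(F)$, and let $\mathrm{CoLie}_k(B_2)$ be $B_2^{\otimes k}$ modulo shuffle products.

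The truncated cobracket $\bar\Delta$ omits the terms having a factor of weight one. Its iterate
$$\bar\Delta^{[k-1]}:\mathcal L_{2k}(F)\longrightarrow \mathrm{CoLie}_k(B_2)$$
kills $\mathcal D_{k-1}$. Goncharov's depth conjecture [Go, Conj. 7.6] predicts:

> **Depth conjecture in weight $2k$ and depth $k$.** The kernel of this map is $\mathcal D_{k-1}\mathcal L_{2k}(F)$.

Matveiakin and Rudenko call this the first obstructed case of the depth conjecture [MR, Conj. 1.3]. It predicts that, modulo $\mathcal D_{k-1}$, the function $\mathrm{Li}_{k;1,\dots,1}(a_1,\dots,a_k)$ behaves like a dilogarithm in each argument. In the terminology of [Ch], it should

- vanish when an argument is 1 (the *Nielsen formula*);
- change sign under $a_i\mapsto 1/a_i$ and under $a_i\mapsto 1-a_i$ (the *Zagier formulas*);
- satisfy the five-term relation (the *Gangl formula*).

**Previous results.** Dan [Da] reduced multiple polylogarithms of weight $n$ to $n-2$ variables. Rudenko [Ru] reduced them to depth $\lfloor n/2\rfloor$, so $k$ is the top depth in weight $2k$.

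For $k=2$, the conjecture was proved by Gangl [Ga], using two-term identities of Zagier, and again by Goncharov and Rudenko [GR]. For $k=3$, Matveiakin and Rudenko [MR, Thm. 1.4] proved the Gangl formula modulo the Zagier formulas. Charlton [Ch] completed this case by proving the Nielsen and Zagier formulas. To my knowledge, no case $k\ge4$ was known, even assuming the Nielsen or Zagier formulas.

**New results.** Let $\mathcal N_k\subset\mathcal L_{2k}(F)$ be the span of the elements $\mathrm{Li}_{k;1,\dots,1}(a_1,\dots,a_k)$ in which some $a_i$ equals 1.

**Theorem A.** *For every $k\ge2$, the kernel of $\bar\Delta^{[k-1]}$ on $\mathcal L_{2k}(F)$ is $\mathcal D_{k-1}\mathcal L_{2k}(F)+\mathcal N_k$. Thus the Zagier and Gangl formulas hold modulo $\mathcal N_k$, and the depth conjecture in weight $2k$ and depth $k$ is equivalent to the Nielsen formula.*

**Theorem B.** *The depth conjecture holds in weight 8 and depth 4. That is, $\bar\Delta^{[3]}$ induces an isomorphism*
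$$\mathcal L_8(F)/\mathcal D_3\mathcal L_8(F)\;\cong\;\mathrm{CoLie}_4(B_2).$$
*In particular, for $a,b,c\in F^\times$ and distinct $x_0,\dots,x_4\in\mathbb P^1(F)$,*
$$\sum_{i=0}^4(-1)^i\,\mathrm{Li}_{4;1,1,1,1}\bigl(a,b,c,[x_0,\dots,\widehat{x_i},\dots,x_4]\bigr)\in\mathcal D_3 .$$

Here $[p,q,r,s]=\dfrac{(p-q)(r-s)}{(p-s)(r-q)}$.

I do not prove the Nielsen formula for $k\ge5$, so the conjecture itself remains open for those $k$. Theorem B does not address the lower-depth cases of the conjecture in weight 8.

**Method.** The starting point is Dan's idea [Da]. He regards an iterated integral as a multilinear, projectively invariant function of logarithmic forms with two poles, and obtains symmetries by moving a pole. We apply this to the forms whose poles are consecutive vertices of a polygon, using Rudenko's quadrangulation formula to evaluate the result. When about half of the vertices alternate between $0$ and $\infty$, very few quadrangulations survive, and the resulting identities are uniform in $k$.

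The strategy of degenerating polygon identities comes from [GR, MR, Ch]. In particular, Charlton's weight 6 proof also passes through two-term symmetries and a four-term relation.

## 2. Known facts

Fix $k\ge2$ and put $M=\mathcal L_{2k}(F)/\mathcal D_{k-1}$. The space $\mathcal L_{2k}(F)$ is spanned by correlators $\mathrm{Cor}(x_0,\dots,x_{2k})$ with $x_i\in F$. Inside a correlator, $x^n$ denotes $n$ consecutive entries equal to $x$. For $a_i\in F^\times$, put
$$\langle a_1,\dots,a_k\rangle=\mathrm{Cor}(0^k,1,a_1,a_1a_2,\dots,a_1\cdots a_k)\in M,$$
and extend this symbol multilinearly to $\mathbb Q[F^\times]^{\otimes k}$.

We use the following facts. For (F1)–(F4), see [MR, §§2, 4], [Ch, §2] and [CMRR].

**(F1) Correlators.** Correlators of weight $2k$ are invariant under cyclic permutations and affine maps, and change sign under reversal. A correlator with $k+1$ equal entries is zero in $M$. Also, $\langle a_1,\dots,a_k\rangle=(-1)^k\mathrm{Li}_{k;1,\dots,1}(a_1,\dots,a_k)$ in $M$.

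**(F2) Shuffles.** By the quasi-shuffle relations, $\langle\ \rangle$ kills shuffle products of nonempty words. A standard consequence is that, for a letter $a$ and words $\mathbf u,\mathbf v$,
$$\langle \mathbf u,a,\mathbf v\rangle=(-1)^{|\mathbf u|}\langle a,\ \tilde{\mathbf u}\sqcup\!\sqcup\,\mathbf v\rangle, \tag{1}$$
where $\tilde{\mathbf u}$ is $\mathbf u$ reversed.

**(F3) Cobracket.** The space $B_2$ is generated by the $\mathrm{Li}_2(a)$, $a\ne0,1$, subject to the five-term relations, and $\mathrm{Li}_2(1)=0$. There is a nonzero constant $c_k$ with
$$\bar\Delta^{[k-1]}\langle a_1,\dots,a_k\rangle=c_k\,\mathrm{Li}_2(a_1)\otimes\dots\otimes\mathrm{Li}_2(a_k).$$

**(F4) Specialization.** For $t_0\in\mathbb P^1(F)$ there is a specialization map $\mathcal L(F(t))\to\mathcal L(F)$ preserving the depth filtration. On a correlator, it takes the limit of the entries after an affine change of coordinate making the limits finite and not all equal. In $M$, it sends $\langle a_1(t),\dots,a_k(t)\rangle$ to $\langle a_1(t_0),\dots,a_k(t_0)\rangle$, read as zero if some $a_i(t_0)$ is $0$ or $\infty$.

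It therefore suffices to prove identities for independent variables. We do so without further comment.

The last fact needs notation. Take noncommuting symbols $X_p$ for $p\in F$, and set $X_\infty=0$. Define a linear map $C$ from power series in these symbols to $M$ by
$$C(X_{p_0}\cdots X_{p_{2k}})=\mathrm{Cor}(p_0,\dots,p_{2k}),$$
with $C=0$ in all degrees other than $2k+1$. Put
$$H_{pq}=(1-X_p)(1-X_q)^{-1}-1=(X_q-X_p)(1-X_q)^{-1}.$$
Up to sign, $C(H_{x_0x_1}H_{x_2x_3}\cdots H_{x_{2l-2}x_{2l-1}})$ is the class of the quadrangular polylogarithm $\mathrm{QLi}_{2k}(x_0,\dots,x_{2l-1})$. This is its definition in [MR, §3.2], written as a generating series.

Let $Q$ be a dissection of the polygon with vertices $x_0,\dots,x_{2k+1}$ into $k$ quadrilaterals, called *cells*. A cell with indices $i<j<l<m$ is *even* or *odd* according to the parity of $i$, and has the *label* $[x_i,x_j,x_l,x_m]^{(-1)^i}$. Root the dual tree at the cell containing the side $x_{2k+1}x_0$. Define
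$$\langle Q\rangle=(-1)^{\#\{\text{odd cells}\}}\sum\langle \ell_1,\dots,\ell_k\rangle .$$
The sum is over the orderings of the cells in which each cell precedes its descendants, and $\ell_i$ is the label of the $i$-th cell.

**(F5) Quadrangulation formula** ([Ru, Thm. 1.2]; for the setting of $\mathcal L(F)$, see [MR] and [Ch, §3]). For distinct points, $\mathrm{QLi}_{2k}(x_0,\dots,x_{2l-1})$ has depth at most $l-1$. For $l=k+1$, its class in $M$ is $\pm\sum_Q\langle Q\rangle$, with a sign depending only on $k$.

## 3. Correlators along a polygon

Identities in $M$ among values of $C$ can be specialized by substitution, one point at a time. Indeed, by (F4), substitution can fail only if all entries of a correlator become equal, or if an entry tends to $\infty$. In both cases the specialization has at most two distinct entries, so it is zero in $M$ by (F1). Substitution also gives zero in these cases.

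Put $Y_p=X_p(1-X_p)^{-1}$.

**Lemma 1.** *$C$ kills every product of at most $k$ factors of the forms $H_{pq}$, $X_p$, $Y_q$ and $X_pY_q$, where $p,q\in\mathbb P^1(F)$.*

*Proof.* For products of factors $H_{pq}$, this follows from (F5) by specialization; for a single factor, use (F1). The other factors are linear combinations of these, since
$$H_{p\infty}=-X_p,\qquad H_{\infty q}=Y_q,\qquad H_{pq}=Y_q-X_p-X_pY_q.\qquad\square$$

**Proposition 2.** *There is a sign $\varepsilon_k$ such that, for all $x_0,\dots,x_{2k+1}\in\mathbb P^1(F)$,*
$$E(x_0,\dots,x_{2k+1}):=\varepsilon_k\,C\bigl((X_{x_1}-X_{x_0})\cdots(X_{x_{2k+1}}-X_{x_{2k}})\bigr)=\sum_Q\langle Q\rangle .$$
*The sum is over those $Q$ in which no side of a cell joins two equal points.*

*Proof.* The argument of $C$ is the lowest-degree term of $\prod_{i=0}^{2k}H_{x_ix_{i+1}}$, so we may replace it by that product.

Put $G_{pq}=1+H_{pq}$, so that $G_{pq}G_{qr}=G_{pr}$. Expand $\prod_i(G_{x_ix_{i+1}}-1)$ over the subsets of $\{0,\dots,2k\}$. A subset with $l$ maximal runs of consecutive integers contributes, up to sign, a product of $l$ factors $G$. Only the subset $\{0,2,\dots,2k\}$ has more than $k$ runs. Substitute $G=1+H$ and apply Lemma 1. Only $\pm C(H_{x_0x_1}H_{x_2x_3}\cdots H_{x_{2k}x_{2k+1}})$ remains, so (F5) proves the claim for distinct points.

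Now specialize. If two adjacent vertices of the polygon are to be equal, identify them first. Each $Q$ then has a label tending to $0$ or $\infty$, so both sides vanish.

Otherwise, fix $Q$ and consider the first step, if any, at which one of its diagonals collapses. The collapsed diagonals form a nonempty forest in the dual tree. A leaf of this forest is a cell with exactly one collapsed side. Its label tends to $0$ or $\infty$, so $\langle Q\rangle$ specializes to zero. If no diagonal collapses, all labels specialize to elements of $F^\times$. $\square$

We record three consequences.

**Spanning.** Extend $E$ multilinearly to divisors, and let $C$ act on tensors of divisors through $p\mapsto X_p$. In the product defining $E$, only one monomial involves all of $x_1,\dots,x_{2k+1}$. Hence, for divisors $D_i$ of degree zero,
$$C(D_0\cdots D_{2k})=\varepsilon_kE(x_0,D_0,\dots,D_{2k}).$$
Taking $D_i=(p_i)-(\infty)$ recovers Rudenko's result that the symbols $\langle a_1,\dots,a_k\rangle$ span $M$.

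**Inversion.** The function $E$ is projectively invariant, because the labels are. Therefore so is $C$ on divisors of degree zero; this is Dan's invariance. The map $t\mapsto1/t$ replaces $X_0$ by $-X_0$, and $X_y$ by $X_{1/y}-X_0$ for $y\neq0$. By (F1), we obtain the known relation
$$\langle 1/a_1,\dots,1/a_k\rangle=(-1)^k\langle a_1,\dots,a_k\rangle. \tag{2}$$

**Cocycle relation.** Put $e_i=X_{x_i}-X_{x_{i-1}}$ for $1\le i\le 2k+2$. Omitting an interior point $x_i$ replaces $e_ie_{i+1}$ by $e_i+e_{i+1}$ in the product $e_1\cdots e_{2k+2}$. Omitting an endpoint deletes the first or last factor. The alternating sum telescopes, so
$$\sum_{i=0}^{2k+2}(-1)^iE(x_0,\dots,\widehat{x_i},\dots,x_{2k+2})=0. \tag{3}$$
This is the functional equation of [MR] modulo lower depth.

## 4. Proof of Theorem A

Throughout this section we work in the quotient $\overline M$ of $M$ by the image of $\mathcal N_k$. Specialization remains valid in $\overline M$. A cell whose opposite vertices coincide has label 1. Thus, in $\overline M$, a quadrangulation contributes to Proposition 2 only if each cell has four distinct points.

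### 4.1. Ladders

Put $z_i=\infty$ for even $i$ and $z_i=0$ for odd $i$. For $l+m=2k$, define
$$K_m(x_0,\dots,x_l)=E(x_0,\dots,x_l,z_m,\dots,z_1,z_0).$$

Now let $l+m=2k+1$, and apply (3) to $(x_0,\dots,x_l,z_m,\dots,z_0)$. Omitting $z_i$ with $0<i<m$ gives zero, because its two neighbours are equal. Omitting $z_0$ gives a polygon that $t\mapsto 1/t$ returns to the standard form. Writing $\mathbf x=(x_0,\dots,x_l)$ and $\mathbf x^{-1}=(1/x_0,\dots,1/x_l)$, we get
$$\sum_{i=0}^l(-1)^iK_m(x_0,\dots,\widehat{x_i},\dots,x_l)+(-1)^{l+1}K_{m-1}(\mathbf x)+K_{m-1}(\mathbf x^{-1})=0. \tag{4}$$

We next list the quadrangulations contributing to $K_m$. No cell contains three $z$-vertices, and so no diagonal joins two $z$-vertices. Each side $z_{i-1}z_i$ therefore lies in its own cell
$$A_i=(x,x',z_i,z_{i-1}),\qquad 1\le i\le m,$$
and every other cell has at most one $z$-vertex. Introduce the involutions
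$$\alpha(a)=1-a,\qquad \beta(a)=\frac a{a-1}.$$
For odd $i$, the cell $A_i$ is even and has label $\alpha(x/x')$. For even $i$, it is odd and has label $\beta(x/x')$.

If $m=k$, there are no other cells. With $a_i=x_{i-1}/x_i$, this gives
$$K_k(x_0,\dots,x_k)=(-1)^{\lfloor k/2\rfloor}\langle\alpha a_1,\beta a_2,\alpha a_3,\dots\rangle. \tag{5}$$

If $m=k-1$, there is exactly one other cell, of one of two kinds.

- **Type I:** the cell $(x_{j-1},x_j,x_{j+1},z_{j-1})$, with $1\le j\le k$. The dual tree is a path starting at the root, and this is its $j$-th cell.
- **Type II:** the cell $(x_{j-1},x_j,x_{j+1},x_{j+2})$, with $1\le j\le k-1$. It is a leaf attached to $A_j$.

In both cases the cells $A_i$ contribute the sign $\eta=(-1)^{\lfloor(k-1)/2\rfloor}$.

### 4.2. A two-term and a four-term relation

**Lemma 3.** *In $\overline M$,*
$$\langle\beta b_1,\alpha b_2,\beta b_3,\dots\rangle=\langle\alpha b_1,\beta b_2,\alpha b_3,\dots\rangle=(-1)^k\langle b_1,\dots,b_k\rangle .$$

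*Proof.* The product defining $K_{k+1}$ has $k+1$ factors $\pm X_0$, so $K_{k+1}=0$ by (F1). Equation (4) with $m=k+1$ then gives $K_k(\mathbf x^{-1})=(-1)^kK_k(\mathbf x)$.

We have $\alpha(1/a)=\beta(\alpha a)$ and $\beta(1/a)=\alpha(\beta a)$. Hence (5) gives the equality of the first and third expressions. Conjugation by $t\mapsto 1/t$ exchanges $\alpha$ and $\beta$, so the other equality follows from (2). $\square$

Since $\lfloor k/2\rfloor+\lfloor(k-1)/2\rfloor=k-1$, equation (5) becomes
$$K_k(x_0,\dots,x_k)=-\eta\,\langle a_1,\dots,a_k\rangle. \tag{6}$$

**Lemma 4.** *Let $\mathbf w=(a_3,\dots,a_k)$ and $y=\dfrac{b(1-a)}{b-1}$. In $\overline M$,*
$$\langle a,b,\mathbf w\rangle+\langle 1-a,b,\mathbf w\rangle=\langle y,ab,\mathbf w\rangle+\langle 1/y,ab,\mathbf w\rangle .$$

*Proof.* Use (4) with $m=k$ and $\mathbf x=(u,\infty,v,x_2,\dots,x_k)$, where $a=u/v$, $b=v/x_2$ and $a_i=x_{i-1}/x_i$.

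Each $A_i$ already contains $0$ and $\infty$, so it cannot contain the second vertex of $\mathbf x$ or of $\mathbf x^{-1}$. In the first sum of (4), only the term omitting that vertex survives. By (6), this term is $\eta\langle a,b,\mathbf w\rangle$.

For the same reason, only the cells of types I and II with $j=1$ can occur in the other two terms of (4). Both are even. In both terms, the type II cell has the label
$$\xi=[u,\infty,v,x_2]=\frac{1-b}{1-ab},\qquad\text{and}\qquad \beta\xi=1/y .$$
The type I cell has a repeated point in $K_{k-1}(\mathbf x)$. In $K_{k-1}(\mathbf x^{-1})$, it has the label $[1/u,0,1/v,\infty]=1/a$.

Use (1) to move $\xi$ to the front, and then apply Lemma 3 and (2). This gives
$$K_{k-1}(\mathbf x)=-\eta\langle\xi,\alpha(ab),\beta a_3,\dots\rangle=-(-1)^k\eta\langle 1/y,ab,\mathbf w\rangle$$
and
$$\begin{aligned}K_{k-1}(\mathbf x^{-1})&=-\eta\langle\xi,\alpha(1/(ab)),\beta(1/a_3),\dots\rangle+\eta\langle 1/a,\alpha(1/b),\beta(1/a_3),\dots\rangle\\&=-\eta\langle y,ab,\mathbf w\rangle+\eta\langle1-a,b,\mathbf w\rangle .\end{aligned}$$
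Substituting in (4), where $(-1)^{l+1}=(-1)^k$, proves the lemma. $\square$

### 4.3. The Zagier formulas

**Lemma 5.** *The function $h_{\mathbf w}(x,y)=\langle x,y,\mathbf w\rangle+\langle 1/x,y,\mathbf w\rangle\in\overline M$ is symmetric in $x$ and $y$.*

*Proof.* For $p+q+r+s=0$, put
$$R(p,q,r,s)=h_{\mathbf w}(-q/s,-p/r).$$
By definition, $R$ is symmetric in $q$ and $s$.

Apply Lemma 4 with $a=p/(p+q)$ and $b=-(p+q)/r$. Its right side is $R(p,q,r,s)$. Its left side is unchanged when $p$ and $q$ are exchanged. So $R$ is symmetric in $p$ and $q$.

By (2), $h_{\mathbf w}(x,y)=(-1)^kh_{\mathbf w^{-1}}(x,1/y)$. The preceding argument, applied to $\mathbf w^{-1}$, therefore shows that $R$ is symmetric in $r$ and $q$.

These three transpositions generate $S_4$. In particular $R(p,q,r,s)=R(q,p,s,r)$. To conclude, take
$$(p,q,r,s)=\bigl(y(1-x),\,-x(1-y),\,x-1,\,1-y\bigr),$$
for which $-q/s=x$ and $-p/r=y$. $\square$

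**Proposition 6.** *In $\overline M$, the symbol $\langle a_1,\dots,a_k\rangle$ changes sign when any one argument $a_i$ is replaced by $1/a_i$ or by $1-a_i$.*

*Proof.* Decompose $\mathbb Q[F^\times]=V_+\oplus V_-$ into eigenspaces of $[a]\mapsto[1/a]$, and let $\pi$ be the projection onto $V_+$. Lemma 5 says that $\langle\pi v,v',\mathbf w\rangle=\langle\pi v',v,\mathbf w\rangle$. So, for $v\in V_+$,
$$\langle v,v',\mathbf w\rangle=\begin{cases}0,&v'\in V_-,\\ \langle v',v,\mathbf w\rangle,&v'\in V_+.\end{cases} \tag{7}$$

Take $v_1,\dots,v_k$, each in $V_+$ or $V_-$, and suppose that $I=\{i:v_i\in V_+\}$ is nonempty. We show that $\langle v_1,\dots,v_k\rangle=0$ by a variant of the Dynkin–Specht–Wever argument.

For $\sigma\in S_k$, put $c_\sigma=\langle v_{\sigma(1)},\dots,v_{\sigma(k)}\rangle$. In noncommuting variables $T_i$, let
$$P=\sum_\sigma c_\sigma\,T_{\sigma(1)}\cdots T_{\sigma(k)}.$$
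By (F2) and Ree's criterion [Re, Ch. 3], $P$ is a multilinear Lie polynomial with coefficients in $\overline M$.

For fixed $i$, the left-normed brackets starting with $T_i$ form a basis of the multilinear Lie polynomials. Each contains exactly one word starting with $T_i$. Therefore
$$P=\sum_{\sigma(1)=i}c_\sigma\,[\cdots[[T_{\sigma(1)},T_{\sigma(2)}],T_{\sigma(3)}],\dots,T_{\sigma(k)}].$$
Sum this identity over $i\in I$. By (7), the terms with $\sigma(2)\notin I$ vanish. The other terms cancel in pairs on exchanging $\sigma(1)$ and $\sigma(2)$. Hence $|I|\,P=0$, and so $P=0$.

This proves the claim for $a_i\mapsto1/a_i$. One of the two symmetries in Lemma 3 acts on the $i$-th argument by $\beta$. Conjugating by it proves the other claim, because $\beta(1/\beta(a))=1-a$. $\square$

### 4.4. The Gangl formula

By Proposition 6, we may now read each argument modulo the relations $[1/a]=[1-a]=-[a]$. Put
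$$\mu(a,b)=[a]+[b]-[ab]+\left[\frac{b(a-1)}{1-b}\right]-\left[\frac{a-1}{a(1-b)}\right].$$
The last two arguments are the cross-ratios $[ab,b,1,\infty]$ and $[ab,b,1,0]$. Thus $-\mu(a,b)$ is the five-term combination for the points $(ab,b,1,0,\infty)$. Any five distinct points are projectively equivalent to points of this form. Direct substitution gives
$$\mu(b,a)=\mu(a,b),\qquad \mu(1/a,1/b)=-\mu(a,b). \tag{8}$$

**Proposition 7.** *In $\overline M$, we have $\langle\mu(a,b),\mathbf w\rangle=0$ for every word $\mathbf w$ of length $k-1$.*

*Proof.* Use (4) with $m=k$ and generic $x_0,\dots,x_{k+1}$, and put $a_i=x_{i-1}/x_i$. Abbreviate
$$\langle v\rangle_j=\langle a_1,\dots,a_{j-1},v,a_{j+2},\dots,a_{k+1}\rangle .$$
By (6) and telescoping, the first sum in (4) equals
$$\eta\sum_{j=1}^k(-1)^j\bigl\langle[a_j]+[a_{j+1}]-[a_ja_{j+1}]\bigr\rangle_j .$$

The label of a cell $A_i$ counts as $-[x/x']$ in $K_{k-1}(\mathbf x)$, and as $+[x/x']$ in $K_{k-1}(\mathbf x^{-1})$. There are $k-1$ such cells. The type II labels agree in the two polygons, so the type II terms cancel in $(-1)^kK_{k-1}(\mathbf x)+K_{k-1}(\mathbf x^{-1})$.

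For an odd cell of type I, the sign of the cell cancels the sign from inverting its label. Since $1/z_{j-1}=z_j$, the type I terms contribute
$$\eta\sum_{j=1}^k\Bigl(\bigl\langle[x_{j-1},x_j,x_{j+1},z_j]\bigr\rangle_j-\bigl\langle[x_{j-1},x_j,x_{j+1},z_{j-1}]\bigr\rangle_j\Bigr).$$
As $z_j=\infty$ exactly when $j$ is even, (4) becomes
$$\sum_{j=1}^k(-1)^j\langle\mu(a_j,a_{j+1})\rangle_j=0. \tag{9}$$

Add (9) to the same equation with $a_1$ replaced by $1/a_1$. The terms with $j\ge2$ cancel by Proposition 6. So the function $\psi(a,b)=\langle\mu(a,b),\mathbf w\rangle$ satisfies $\psi(1/a,b)=-\psi(a,b)$.

By (8), $\psi$ is symmetric, and hence $\psi(1/a,1/b)=\psi(a,b)$. But (8) also gives $\psi(1/a,1/b)=-\psi(a,b)$. Therefore $\psi=0$. $\square$

*Proof of Theorem A.* By Proposition 7 and (1), the symbol satisfies the five-term relation in every argument in $\overline M$. By (F2) and (F3), it defines a map $\mathrm{CoLie}_k(B_2)\to\overline M$. This map is surjective because the symbols span $M$.

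By (F3), $\bar\Delta^{[k-1]}$ descends to $\overline M$, and the composite
$$\mathrm{CoLie}_k(B_2)\to\overline M\to\mathrm{CoLie}_k(B_2)$$
is multiplication by $c_k\ne0$. Both maps are therefore isomorphisms. $\square$

## 5. Proof of Theorem B

Let $k=4$. We now work in $M$ itself. By Theorem A and (1), it suffices to prove that $\langle1,a,b,c\rangle=0$. Put
$$\Gamma(u,v,y)=\mathrm{Cor}(0^4,u,v,1,1,y)=\langle a,b,1,c\rangle,\qquad (a,b,c)=(v/u,\,1/v,\,y).$$
We find symmetries of $\Gamma$ whose signs are incompatible.

**Step 1: a symmetry moving only $v$.** Apply Lemma 1 to the product of four factors
$$(X_yY_0)(X_0Y_0)(X_0Y_u)(X_vY_1).$$
Its lowest term has degree 8 and contains $X_0$ four times. The terms of degree 9 with a fifth $X_0$ vanish by (F1). In the two remaining terms, $X_u$ or $X_1$ is doubled. By cyclic symmetry,
$$\langle1,a,b,c\rangle+\langle a,b,1,c\rangle=0. \tag{10}$$

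By (1),
$$\langle a,b,1,c\rangle=\langle1,b,a,c\rangle+\langle1,b,c,a\rangle+\langle1,c,b,a\rangle .$$
Put $S(a,b,c)=\langle1,a,b,c\rangle+\langle1,b,a,c\rangle$. Then (10) reads $S(a,b,c)=-S(b,c,a)$. Applying this three times gives $S=0$.

By (10), $\langle a,b,1,c\rangle$ is therefore antisymmetric in $a$ and $b$. Equivalently,
$$\Gamma(u,u/v,y)=-\Gamma(u,v,y). \tag{11}$$

**Step 2: a symmetry of order three.** For $1\le i\le5$, put $p_i=\mathrm{Cor}(0^i,u,v,1^{6-i},y)$. By (F1), $p_1=p_5=0$. Apply Lemma 1 to
$$(X_yY_0)(X_u)(X_vY_1)\qquad\text{and}\qquad(X_yY_0)(Y_0)(X_u)(X_vY_1).$$
Since $Y_0^2=\sum_{i\ge2}(i-1)X_0^i$, we obtain
$$p_2+p_3+p_4=0,\qquad p_2+2p_3+3p_4=0.$$
Hence $p_2=p_4=\Gamma(u,v,y)$.

On the other hand, reversal, cyclic symmetry and the affine map $t\mapsto1-t$ give
$$p_2=-\mathrm{Cor}(1^4,v,u,0,0,y)=-\Gamma(1-v,1-u,1-y).$$
By (2), we also have $\Gamma(u,v,y)=\Gamma(1/u,1/v,1/y)$.

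Let $\rho(t)=1-1/t$. This map has order three and permutes $0,1,\infty$ cyclically. The last two relations combine to give $\Gamma(u,v,y)=-\Gamma(\rho v,\rho u,\rho y)$. Applying this four times yields
$$\Gamma(\rho u,\rho v,\rho y)=\Gamma(u,v,y). \tag{12}$$

**Step 3: the signs.** Fix $u$ and $y$. The three double transpositions of $\{0,1,\infty,u\}$ are induced by Möbius involutions $\tau_1,\tau_2,\tau_3$, and these satisfy $\tau_1\tau_2\tau_3=\mathrm{id}$.

One of them is $v\mapsto u/v$, which exchanges $0$ with $\infty$ and $1$ with $u$. By (11), applying it to $v$ changes the sign of $\Gamma$. Conjugating (11) by the symmetry (12) and by its square gives the same statement for the other two. Thus $\Gamma(u,\tau_iv,y)=-\Gamma(u,v,y)$ for $i=1,2,3$, and
$$\Gamma(u,v,y)=\Gamma(u,\tau_1\tau_2\tau_3v,y)=-\Gamma(u,v,y).$$

So $\Gamma=0$. By (10) and specialization, $\langle1,a,b,c\rangle=0$ for all $a,b,c\in F^\times$. Hence $\mathcal N_4\subset\mathcal D_3$, and Theorem B follows from Theorem A and (F3). $\square$
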